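\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\Heis}{\mathrm{Heis}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\begin{document}

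\title[Conjugacy growth of nilpotent groups]{On nilpotent groups with
conjugacy growth \\ of irrational degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The conjugacy growth function of a finitely generated group counts the
conjugacy classes that meet the ball of radius $n$. Guba and Sapir asked how
this function behaves for nilpotent groups, and Evetts raised the question of
its quasi-isometry invariance among them. We show that there is no analogue of
the Bass--Guivarc'h formula. For every positive real algebraic number $\beta$
we construct two lattices in a single nilpotent Lie group of class four whose
conjugacy growth has degrees $D$ and $D+\beta$, for some integer $D$. Thus the
degree can be irrational, and it is not a quasi-isometry invariant. Moreover,
the counting function of any Diophantine equation occurs, on a logarithmic
scale, as a secondary factor. Hence no algorithm decides whether the conjugacy
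growth of a nilpotent group is equivalent to a power of $n$. Finally, the
profinite completion and the real Mal'cev completion together do not determine
the conjugacy growth. The proofs rest on a general procedure that converts
counts of integral points on varieties into counts of conjugacy classes.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Let $\Gamma$ be a group with a fixed finite generating set. Its
\emph{conjugacy growth function} $c_\Gamma(n)$ is the number of conjugacy
classes containing an element of word length at most $n$. We write
$f\preccurlyeq g$ if $f(n)\le Cg(Cn)$ for some $C\in\N$ and all large $n$, and
$f\simeq g$ if $f\preccurlyeq g\preccurlyeq f$. Up to $\simeq$, the function
$c_\Gamma$ does not depend on the generating set. If $\Gamma$ is the
fundamental group of a closed Riemannian manifold, then $c_\Gamma(n)$ is
equivalent to the number of free homotopy classes of closed geodesics of length
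at most $n$. This was the point of view of Babenko~\cite{Bab}; a systematic
study was begun by Guba and Sapir~\cite{GS}.

Hull and Osin~\cite{HO} showed that essentially any function occurs for some
finitely generated group. For soluble groups and for linear groups, in
contrast, the conjugacy growth is exponential unless the group is virtually
nilpotent~\cite{BC,BCLM}. In these classes only the virtually nilpotent case
remains. There $c_\Gamma$ is polynomially bounded, and we call
\[
 \deg c_\Gamma=\lim_{n\to\infty}\frac{\log c_\Gamma(n)}{\log n}
\]
the \emph{degree} of conjugacy growth, provided that the limit exists.

The familiar counting functions of nilpotent groups are very regular. By the
formula of Bass and Guivarc'h~\cite{Bas,Gu}, the word growth is equivalent to
$n^d$, with an integer $d$ that is read off from the lower central series. By a
theorem of du Sautoy and Grunewald~\cite{dSG}, the subgroup growth is asymptotic
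to $cn^a(\log n)^b$ with $a\in\Q$ and $b\in\N_0$. Guba and Sapir~\cite{GS}
posed the problem of finding precise estimates for the conjugacy growth.

The known answers suggest a similar regularity. The Heisenberg group
$\Heis(\Z)$ has conjugacy growth $n^2\log n$, and the higher Heisenberg groups
have conjugacy growth $n^{2r}$; see \cite{Bab,GS}. Evetts~\cite{Ev} treated all
class-two nilpotent groups with infinite cyclic derived subgroup, obtaining
$n^d$ or $n^d\log n$ with $d\in\N$. He also raised the question whether
conjugacy growth is a quasi-isometry invariant of nilpotent groups. For groups
of Heisenberg type, twisted conjugacy growth, which governs the passage to
finite extensions, is studied in \cite{EL,Va1}, and the conjugacy growth series
in \cite{Va2}. In all previous examples of which we are aware, the degree is an
integer.

\subsection{Main results and open questions}
Our first result shows that these examples are not representative.

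\begin{theorem}\label{thm:alg}
Let $\beta>0$ be a real algebraic number. There exist $D\in\N$ and lattices
$\Gamma,\Gamma'$ in one and the same simply connected, metabelian, nilpotent
Lie group of class $4$ such that
\[
 \deg c_\Gamma=D+\beta\qquad\text{and}\qquad c_{\Gamma'}(n)\simeq n^D .
\]
\end{theorem}

Lattices in a nilpotent Lie group are cocompact, so $\Gamma$ and $\Gamma'$ are
quasi-isometric.

\begin{corollary}
The degree of conjugacy growth of a finitely generated torsion-free nilpotent
group can be irrational, and it is not a quasi-isometry invariant among such
groups.
\end{corollary}

On a finer scale, every Diophantine equation leaves a trace. For
$F\in\Z[k_1,\dots,k_l]$ we put
$N_F(T)=1+\#\{k\in\Z^l\mid F(k)=0,\ \max_i|k_i|\le T\}$.

\begin{theorem}\label{thm:dioph}
Given an integer polynomial $F$ of degree at most $\delta\in\N$, one can
compute finite presentations of two quasi-isometric torsion-free nilpotent
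groups $\Gamma,\Gamma'$ of class $4$ such that, for some $D\in\N$ and $C>1$, we
have $c_{\Gamma'}(n)\simeq n^D$ and
\[
 n^DN_F\big(C^{-1}(\log n)^{1/(6\delta)}\big)\preccurlyeq c_\Gamma(n)
 \preccurlyeq n^DN_F\big(C(\log n)^{1/(6\delta)}\big).
\]
\end{theorem}

\begin{corollary}\label{cor:undec}
There is a nilpotent group with conjugacy growth $n^D\log\log n$. No algorithm
decides, given a finite presentation of a torsion-free nilpotent group of class
$4$, whether its conjugacy growth is equivalent to a power of $n$. Nor does any
algorithm decide whether two quasi-isometric groups of this kind have
equivalent conjugacy growth.
\end{corollary}

Word growth depends only on the real Mal'cev completion, and subgroup growth
only on the profinite completion. Conjugacy growth escapes both at once.

\begin{theorem}\label{thm:prof}
For every $N\in\N$ there are $D\in\N$ and finitely generated torsion-free
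nilpotent groups $\Gamma_1,\Gamma_2$ of class $4$, with isomorphic profinite
completions and isomorphic real Mal'cev completions, such that
$c_{\Gamma_1}(n)\succcurlyeq n^{D+N}$ and $c_{\Gamma_2}(n)\preccurlyeq n^D$.
\end{theorem}

Our constructions leave the following open.

\begin{question}
Does $\deg c_\Gamma$ exist for every finitely generated nilpotent group
$\Gamma$, and is it always algebraic? Is it rational in class two?
\end{question}

Theorems~\ref{thm:alg} and~\ref{thm:dioph} are applications of a transfer
principle. A \emph{system} consists of finitely many polynomials
$P_j\in\Z[x_1,\dots,x_l]$ and a set $I\subseteq\{1,\dots,l\}$. Its solution set
is
\[
 S=\{x\in\Q^l\mid P_j(x)=0\text{ for all }j,\ x_i\ge0\text{ for }i\in I\}.
\]
We set $\|x\|=\max\{1,|x_1|,\dots,|x_l|\}$ and, for $T\ge1$ and $q\in\N$,
\[
 N_S(T,q)=\#\{x\in S\cap q^{-1}\Z^l\mid \|x\|\le T\}.
\]

\begin{theorem}\label{thm:transfer}
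Let $e\ge2$ be an integer and let $S$ be the solution set of a system whose
polynomials have degree less than $e$. Suppose that
\begin{equation}\label{eq:stable}
 N_S(T,q)\ll q^\gamma\,T^\kappa g(T)\qquad(T\ge1,\ q\in\N),
\end{equation}
where $\gamma,\kappa\ge0$ and $g\ge1$ is non-decreasing. Then there are
$D\in\N$ and lattices $\Gamma,\Gamma'$ in a simply connected, metabelian,
nilpotent Lie group of class $4$ such that
\[
 n^D\big(1+N_S(n^{1/e},1)\big)\preccurlyeq c_\Gamma(n)\preccurlyeq
 n^{D+\kappa/e}g(n^2)\qquad\text{and}\qquad c_{\Gamma'}(n)\simeq n^D .
\]
Presentations of $\Gamma$ and $\Gamma'$ can be computed from the system, the
number $e$ and an integer upper bound for $\gamma$ and $\kappa$.
\end{theorem}

The method resembles an idea of Berman, Klopsch and Onn~\cite{BKO}. They count
pro-isomorphic subgroups by summing, over a simple base, a weight $\vartheta$
that measures a set of unipotent elements subject to integrality constraints.
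Instead of evaluating $\vartheta$ one layer at a time, which requires the
lifting condition of \cite{dSL}, they impose the constraints from several
layers simultaneously. The weight then ceases to be a character and starts to
count solutions of a quadratic equation. Our weight is an archimedean analogue,
with bounds on word length in place of integrality, and we design the competing
constraints so that $\vartheta$ is concentrated on a prescribed variety.

Three ideas are borrowed. Placing a variety in a nilpotent group as the
degeneracy locus of a commutator matrix goes back at least to du
Sautoy~\cite{dS}. Garcia-Fritz, Pasten and Vidaux~\cite{GPV} used comparisons
of heights on an elliptic curve to interpret arithmetic; we need a version that
tolerates errors. Obtaining irrational invariants from quadratic forms attached
to a product of elliptic curves follows Cutkosky~\cite{Cu}.

\subsection{Plan of the paper}
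Section~\ref{sec:groups} reduces the construction of groups to a counting
problem for weighted Lie lattices of class two. Section~\ref{sec:machine}
introduces the functions $\vartheta$ and proves Theorem~\ref{thm:transfer}.
Theorems~\ref{thm:alg}, \ref{thm:dioph} and~\ref{thm:prof} are proved in
Sections~\ref{sec:alg}, \ref{sec:dioph} and~\ref{sec:prof}.

\subsection{Notation}
We write $f\ll g$ or $f=O(g)$ if $|f|\le Cg$, and $f\asymp g$ if
$f\ll g\ll f$. Implied constants may depend on the group or system under
discussion, but never on $n$, $T$, $q$ or the points being counted. For
$x\in\Q^l$, the least common denominator of the entries is $\den(x)$.

A \emph{weighted module} $W$ is a free $\Z$-module with a finite basis whose
members carry weights $w_i\in\N$. We put $\wt W=\sum_i w_i$, and $W_j$ is the
span of the basis vectors of weight $j$. For $n\in\N$, the box
$W[n]\subseteq\R\otimes W$ is defined by $|x_i|\le n^{w_i}$, and
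$W(n)=W\cap W[n]$. Thus $|W(n)|\asymp n^{\wt W}$.

\section{Nilpotent groups attached to weighted Lie lattices}\label{sec:groups}

\subsection{Lattice points in boxes}
Let $\Omega\subseteq\R^m$ be a box centred at the origin and let
$\Lambda_0\le\Lambda\le\Z^m$ be subgroups. We denote by
$\nu(\Lambda/\Lambda_0,\Omega)$ the number of cosets of $\Lambda_0$ in
$\Lambda$ that meet $\Omega$.

\begin{lemma}\label{lem:box}
For $t\ge1$ we have $|\Lambda\cap t\Omega|\le(2t+1)^m|\Lambda\cap\Omega|$.
With constants depending only on $m$ and $t$,
\[
 \nu(\Lambda/\Lambda_0,t\Omega)\asymp
 |\Lambda\cap\Omega|\,/\,|\Lambda_0\cap\Omega| .
\]
\end{lemma}

\begin{proof}
Take a maximal subset of $\Lambda\cap t\Omega$ in which no two distinct points
differ by an element of $\Omega$. The translates of $\frac12\Omega$ by these
points are disjoint and lie in $(t+\frac12)\Omega$, so there are at most
$(2t+1)^m$ points. The translates of $\Lambda\cap\Omega$ by them cover
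$\Lambda\cap t\Omega$. This is the first claim. The second follows, since
$\nu=\nu(\Lambda/\Lambda_0,t\Omega)$ satisfies
$\nu\,|\Lambda_0\cap t\Omega|\le|\Lambda\cap2t\Omega|$ and
$|\Lambda\cap t\Omega|\le\nu\,|\Lambda_0\cap2t\Omega|$.
\end{proof}

\subsection{Conjugacy classes of a normal subgroup}
Let $G$ be a finitely generated nilpotent group whose ball $B_G(n)$ has
$O(n^{d_G})$ elements, and let $\pi\colon G\to Q=\Z^k$ be an epimorphism with
kernel $H$, where $k\ge1$. Let $c_{H,G}(n)$ be the number of $H$-conjugacy
classes of $H$ that meet $B_G(n)$. Put $r=k+d_G$, and let $G$ act on
$M=\Z^r\oplus Q^r$ by
\[
 g\cdot(m,s)=(m,\,s+m\otimes\pi(g)),\qquad\text{where }
 m\otimes y=(m_1y,\dots,m_ry).
\]

\begin{lemma}\label{lem:normal}
The group $\Gamma=M\rtimes G$ satisfies
$c_\Gamma(n)\simeq n^{2kr+d_G}\,c_{H,G}(n)$.
\end{lemma}

\begin{proof}
We use maximum norms on $\Z^r$, $Q$ and $Q^r$. The commutator of $(m,0)$ and
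$g$ is $(0,\pm m\otimes\pi(g))$. It follows that the word length of $(m,s)g$ is
$\asymp|m|+|s|^{1/2}+|g|$. So we may count the classes of elements with
$|m|\le n$, $|s|\le n^2$ and $g\in B_G(n)$. Conjugation by $(m',s')\in M$
replaces $s$ by $s-m'\otimes\pi(g)$. Conjugation by $g'\in G$ replaces $s$ by
$s+m\otimes\pi(g')$ and conjugates $g$.

If $\pi(g)\ne0$, each component of $s$ matters only modulo $\Z\pi(g)$. As
$|\pi(g)|\ll n$, Lemma~\ref{lem:box} leaves $O(n^{2k-1})$ possibilities for
each component. These elements therefore give $O(n^{2kr+d_G})$ classes. The
elements with $m=0$ satisfy the same bound.

The remaining classes correspond to the orbits of $Q=G/H$ on triples
$(m,s,\mathcal C)$, where $m\ne0$ and $\mathcal C$ is a conjugacy class of $H$.
This action is free. Let $\mathcal T(n)$ be the set of triples with $|m|\le n$,
$|s|\le n^2$ and $\mathcal C\cap B_G(n)\ne\varnothing$, so that
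$|\mathcal T(n)|\asymp n^{r+2kr}c_{H,G}(n)$. An orbit meeting $\mathcal T(n)$
has at least $n^k$ members in $\mathcal T(Cn)$, for a suitable constant $C$:
apply the elements $y\in Q$ with $|y|\le n$. Conversely, a positive proportion
of $\mathcal T(n)$ satisfies $|m|\ge n/2$. An orbit with such an $m$ has
$O(n^k)$ members in $\mathcal T(n)$, because $|m\otimes y|\le2n^2$ forces
$|y|\le4n$. Since $r-k=d_G$, the lemma follows.
\end{proof}

\subsection{Realising the weights}

\begin{definition}
A \emph{weighted Lie lattice} is a Lie ring $L=V\oplus Z$, where
$V=V_1\oplus V_2$ and $Z=Z_2\oplus Z_3\oplus Z_4$ are weighted modules, $Z$ is
central, and
\[
 [V_1,V_1]\subseteq Z,\qquad [V_1,V_2]\subseteq Z_3\oplus Z_4,\qquad
 [V_2,V_2]=0 .
\]
We put
\[
 b_L(n)=\sum_{v\in V(n)}\nu\big(Z/[v,V],\,Z[n]\big).
\]
\end{definition}

The weights need not come from the lower central series of $L$. They can,
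however, be induced from that of a larger group.

\begin{proposition}\label{prop:group}
From a weighted Lie lattice $L$ with $Z_4\ne0$ one can effectively construct a
finitely generated torsion-free metabelian nilpotent group $\Gamma_L$ of class
$4$ such that
\[
 c_{\Gamma_L}(n)\simeq n^{D}\,b_L(n),
\]
where $D\in\N$ depends only on the ranks of the $V_j$ and $Z_j$. An isomorphism
$\R\otimes L\to\R\otimes L'$, respectively $\Z_p\otimes L\to\Z_p\otimes L'$,
that respects all summands $V_j$ and $Z_j$ induces an isomorphism between the
real Mal'cev completions, respectively the pro-$p$ completions, of $\Gamma_L$
and $\Gamma_{L'}$.
\end{proposition}

\begin{proof}
Let $V_2'$ be a copy of $V_2$, of weight $1$. For $0\le i<j$ let $Z_j^{(i)}$ be
a copy of $Z_j$, of weight $j-i$, with $Z_j^{(0)}=Z_j$, and let $\widehat Z$ be
the direct sum of all these copies. Extend the bracket of $L$ to
$\mathfrak n=V\oplus V_2'\oplus\widehat Z$ by making $\widehat Z$ central and
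setting
\[
 [u,v']=[u,v]^{(1)}\quad(u\in V,\ v\in V_2),\qquad [V_2',V_2']=0 .
\]
Define a linear map $X$ on $\mathfrak n$ by $X(L)=0$, $Xv'=v$ and
$Xz^{(i)}=z^{(i-1)}$ for $i\ge1$. It is a derivation: $X[u,v']=[u,v]$, and
$[v,w']+[v',w]=0$ for $v,w\in V_2$ because $[V_2,V_2]=0$.

Put $\fg=\Z X\ltimes\mathfrak n$, with $X$ of weight $1$. The bracket of basis
vectors of weights $i$ and $j$ involves only weights $\ge i+j$, and every basis
vector of weight $j$ lies in the image of $(\operatorname{ad}X)^{j-1}$. Hence
the $j$th term of the lower central series of $\fg$ is spanned by the basis
vectors of weight $\ge j$. In particular, $\fg$ has class $4$. It is
metabelian, as $[\fg,\fg]\subseteq V_2\oplus\widehat Z$.

Multiply the bracket by $6$. Then the Baker--Campbell--Hausdorff formula, whose
coefficients in degrees $2,3,4$ have denominators $2,12,24$, makes the set
$\fg$ into a group $G$, a lattice in the Lie group $\R\otimes\fg$. By
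Guivarc'h's estimate (\cite{Gu}; see also \cite[\S2]{Br}), in exponential
coordinates adapted to the lower central series the word length of $x\in G$ is
$\asymp\max_i|x_i|^{1/w_i}$. So we may replace the balls of $G$ by the boxes
$\fg(n)$.

The subset $\fh=V\oplus\widehat Z$ is a normal subgroup $H$ of $G$, with free
abelian quotient $Q=\fg/\fh$. In terms of the original bracket, the $H$-class
of $v+z$ is $v+z+6[v,V]$. Since $6[v,V]$ has bounded index in $[v,V]$, we
obtain $c_{H,G}(n)\simeq n^{\wt\widehat Z-\wt Z}\,b_L(n)$. Let $\Gamma_L$ be the
group in Lemma~\ref{lem:normal}, with $d_G=\wt\fg$. Its derived subgroup is
$Q^r\times[G,G]$, with $Q^r$ central, and $[G,G]$ centralises $M$. Thus
$\Gamma_L$ is metabelian of class $4$.

The group law on $\Gamma_L=M\times\fg$ is given by explicit integer
polynomials, and there is a central series of coordinate subgroups with
infinite cyclic factors. This yields a finite presentation. It also shows that
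the Mal'cev and pro-$p$ completions are obtained by taking coordinates in $\R$
and in $\Z_p$. All steps of the construction are natural with respect to
isomorphisms that respect the summands $V_j$ and $Z_j$.
\end{proof}

\section{Machinery for turning point counts into class counts}
\label{sec:machine}

\subsection{Blocks and the functions $\vartheta$}
Fix a weighted module $A=A_1\oplus A_2$ with $A_1=\Z$ and $A_2\ne0$. Put
$d=\wt A\ge3$, and write $a_0$ for the $A_1$-coordinate of $a\in A$. A
\emph{block} is a weighted Lie lattice $(A\oplus U)\oplus Z$ in which $U$ has
weight $1$ and $[A,A]=0$. For $a\in A(n)$ we define
\[
 \vartheta(a)=\sum_{u\in U(n)}\frac{1}{\big|[a+u,U]\cap Z[n]\big|}\,.
\]
Trivially $\vartheta(a)\le|U(n)|$. We need four types of block. In the first
three, $[U,U]=0$.

\begin{itemize}
\item[I.] Here $U=\Z$, the module $Z$ is a copy of $A$ with all weights raised
by $1$, and $[a,u]=ua$.
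\item[II.] Given a linear form $\ell\colon A\to\Z$, take $U=Z=\Z$, with $Z$ of
weight $3$, and $[a,u]=\ell(a)u$.
\item[III.] Given three coordinates $a_1,a_2,a_3$ on $A$, not necessarily
distinct from one another or from $a_0$, take $U=Z=\Z^2$, with weights $3,4$ on
$Z$, and
\[
 [a,u]=\begin{pmatrix}a_0&a_1\\a_2&a_3\end{pmatrix}u .
\]
We write $\Delta(a)=a_0a_3-a_1a_2$.
\item[IV.] Take $U=Z=\Z\oplus\Z^2$, with weights $2,3,3$ on $Z$. For
$u=(u_0,\bu)$ and $u'=(u_0',\bu')$ put $[a,u]=(a_0u_0,0)$ and
$[u,u']=(0,u_0\bu'-u_0'\bu)$.
\end{itemize}

\begin{lemma}\label{lem:theta}
Let $a\in A(n)$.
\begin{itemize}
\item[I.] If $a_0\ne0$ then $\vartheta(a)\le1$. If $|a_0|\ge n/2$ then
$\vartheta(a)\asymp1$.
\item[II.] If $\ell(a)=0$ then $\vartheta(a)\asymp n$. Otherwise
$\vartheta(a)\ll1$.
\item[III.] Let $a_0\ne0$ and $q=\den(a_1/a_0)$. If $\Delta(a)\ne0$ then
$\vartheta(a)\ll n^{-1}$. If $\Delta(a)=0$ then $\vartheta(a)\ll q^{-1}$, and
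$\vartheta(a)\asymp1$ if in addition $q=1$ and $|a_0|\ge n/2$.
\item[IV.] We have $\vartheta(a)\asymp\max\{1,|a_0|\}$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $\Lambda=[a+u,U]$ and $\omega=|\Lambda\cap Z[n]|$.

I. Here $\Lambda=\Z a$ and $Z[n]=nA[n]$. So $\omega\ge2n+1$ if $a\ne0$, and
$\omega\le4n+1$ if $|a_0|\ge n/2$.

II. If $\ell(a)=0$ then $\omega=1$. Otherwise $\omega\gg n$, because
$|\ell(a)|\ll n^2$.

III. If $\Delta(a)\ne0$, then $\Lambda$ has index $|\Delta(a)|\le2n^4$ in $Z$.
As $|Z(n)|\asymp n^7$, Lemma~\ref{lem:box} gives $\omega\gg n^3$. If
$\Delta(a)=0$, the second row of the matrix is $a_2/a_0$ times the first. Since
$\gcd(a_0,a_1)=|a_0|/q$, the group $\Lambda$ is generated by $q^{-1}(a_0,a_2)$.
Hence $\omega\ge qn^2$, and $\omega\le4n^2+1$ if $q=1$ and $|a_0|\ge n/2$.

IV. If $u_0\ne0$ then $\Lambda\supseteq0\oplus u_0\Z^2$ and $\omega\gg n^4$, so
these terms contribute $O(n^{-1})$. If $u_0=0$ then $\Lambda=\Z(a_0,-\bu)$. For
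$a_0\ne0$ the first coordinate gives the stronger constraint, so that
$\omega\asymp n^2/|a_0|$, and the sum over $\bu$ is $\asymp|a_0|$. For $a_0=0$
the term $\bu=0$ contributes $1$, and all other terms have $\omega\gg n^2$.
\end{proof}

Blocks of types II and III favour solutions of linear and quadratic equations,
but they favour the degenerate solution $a=0$ most of all. Type IV corrects
this. There the layers of weights $2$ and $3$ impose different bounds on the
same conjugating element, and the first bound disappears when $a_0=0$.

\subsection{A product formula}
The \emph{amalgam} of finitely many blocks $(A\oplus U_{\mathsf B})\oplus
Z_{\mathsf B}$ is the weighted Lie lattice with $V=A\oplus U$,
$U=\bigoplus U_{\mathsf B}$ and $Z=\bigoplus Z_{\mathsf B}$, in which different
summands $U_{\mathsf B}$ commute. We put
$\Theta(a)=\prod_{\mathsf B}\vartheta_{\mathsf B}(a)$.

\begin{lemma}\label{lem:product}
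Let $L$ be an amalgam of blocks, $d$ of which are of type I. Then
\[
 \sum_{a\in A(n)}\Theta(a)\ \ll\ \frac{b_L(n)}{n^{\wt Z-d}}\ \ll
 \sum_{\substack{a\in A(n)\\a_0\ne0}}\frac{n}{|a_0|}\,\Theta(a)
 +n^d\sum_{\substack{a\in A(n)\\a_0=0}}\Theta(a).
\]
\end{lemma}

\begin{proof}
Let $v=a+u\in V(n)$. Put $\Lambda=[v,V]$,
$\Lambda_0=[v,U]=\bigoplus_{\mathsf B}[a+u_{\mathsf B},U_{\mathsf B}]$ and
$\nu_v=\nu(\Lambda/\Lambda_0,Z[n])$. By Lemma~\ref{lem:box},
\[
 \nu(Z/\Lambda,Z[n])\asymp\frac{n^{\wt Z}}{\nu_v\,|\Lambda_0\cap Z[n]|},
 \qquad\text{and}\qquad
 \sum_{u\in U(n)}\frac1{|\Lambda_0\cap Z[n]|}=\Theta(a).
\]
Let $m=(m_1,\dots,m_d)$ collect the components of $u$ in the blocks of type I.
The group $\Lambda_0$ does not depend on $m$. It therefore suffices to estimate
the average of $1/\nu_v$ over $m$, with the other coordinates of $v$ fixed.

The homomorphism $\psi\colon A\to\Lambda/\Lambda_0$,
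$a'\mapsto[v,a']+\Lambda_0$, is surjective. It kills $a$, because
$[v,a]=-[v,u]$. In the $j$th block of type I, the component of $[v,a']$ is
$-m_ja'$ and that of $\Lambda_0$ is $\Z a$.

Suppose that $|m_1|\ge n/2$. If the coset $\psi(a')$ meets $Z[n]$, then
$m_1a'\in\Z a+nA[n]$, whence $a'\in\R a+2A[n]\subseteq\Z a+3A[n]$. Thus
$\nu_v\ll n^d$ for a positive proportion of all $m$. This gives the lower bound.

Now suppose that $a_0\ne0$ and $m\ne0$. If $\psi(a')=0$ then
$\gcd(m)\,a'\in\Z a$, so the fibres of $\psi$ on $A(n)$ have
$O(n\gcd(m)/|a_0|)$ elements. The conditions on the weights show that
$[v,A(n)]\subseteq CZ[n]$ for a constant $C$. By Lemma~\ref{lem:box},
\[
 1/\nu_v\ll n^{-d}\gcd(m)\,n/|a_0| .
\]
We have $\sum_{m\ne0}\gcd(m)\le\sum_{j\le n}j(3n/j)^d\ll n^d$, since $d\ge3$.
For $m=0$ we use $\nu_v\ge1$. Hence the average of $1/\nu_v$ is
$O(n^{-d}\,n/|a_0|)$. For $a_0=0$ we use $\nu_v\ge1$ throughout.
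\end{proof}

\subsection{Affine varieties}
Let $P_1,\dots,P_t\in\Z[x_1,\dots,x_l]$ have degree at most $e$, and let
$Y\subseteq\Q^l$ be their set of common zeros. Let $A$ have coordinates
$a_\alpha$, indexed by the $\alpha\in\N_0^{\,l}$ with
$|\alpha|=\sum_i\alpha_i\le e$. The coordinate $a_0$ has weight $1$ and all
others have weight $2$. Write $\be_i$ for the unit vectors in $\N_0^{\,l}$.

Replacing each monomial $x^\alpha$ in $P_j$ by $a_\alpha$ gives a linear form
$\ell_j$, hence a block of type II. For each of the $t'$ pairs $(i,\alpha)$
with $1\le i\le l$ and $|\alpha|<e$, the matrix
\begin{equation}\label{eq:matrix}
 \begin{pmatrix}a_0&a_{\be_i}\\a_\alpha&a_{\alpha+\be_i}\end{pmatrix}
\end{equation}
gives a block of type III. For an integer $J\ge d$, let $L$ be the amalgam of
$J$ copies of each of these $t+t'$ blocks, $d$ blocks of type I and $R=3d+2Jt'$
blocks of type IV.

\begin{proposition}\label{prop:variety}
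Suppose that $N_Y(T,q)\ll q^\gamma T^\kappa g(T)$ as in \eqref{eq:stable}, and
that $J\ge\max\{\gamma+2,\kappa+1\}$. Then, with $D=\wt Z-d+Jt+R+1$,
\[
 n^DN_Y(n^{1/e},1)\ll b_L(n)\ll n^{D+\kappa/e}g(n^2).
\]
\end{proposition}

\begin{proof}
Put $\Theta^*=n^{-Jt-R}\,\Theta$. Call $a\in A(n)$ \emph{special} if $a_0\ne0$
and all the forms $\ell_j$ and all determinants of the matrices
\eqref{eq:matrix} vanish at $a$. This means that
$a=a_0(x^\alpha)_\alpha$ for a unique $x\in Y$.

If $x\in Y\cap\Z^l$, $\|x\|^e\le n$ and $n/2\le a_0\le n$, then
$a=a_0(x^\alpha)_\alpha$ lies in $A(n)$, and $\Theta^*(a)\asymp1$ by
Lemma~\ref{lem:theta}. Lemma~\ref{lem:product} now gives the lower bound.

For the upper bound, Lemma~\ref{lem:theta} and the inequality
$\den(x)\le\prod_i\den(x_i)$ give
\[
 \Theta^*(a)\ll
 \begin{cases}
 n^{d+2Jt'-R}=n^{-2d}&\text{if }a_0=0,\\
 (|a_0|/n)^R\,n^{-J}&\text{if $a_0\ne0$ and $a$ is not special},\\
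 (|a_0|/n)^R\,\den(x)^{-J}&\text{if $a$ is special}.
 \end{cases}
\]
In the first case we used the trivial bound for the types I--III. As
$|A(n)|\ll n^d$, the first two cases contribute $O(n^{D-1})$ to the bound for
$b_L(n)$ in Lemma~\ref{lem:product}. In the third case
$1\le|a_0|\le n\min\{1,n\|x\|^{-e}\}$. Summing over $a_0$ and using $R\ge J$,
we see that this case contributes
\[
 \ll n^D\sum_{x\in Y,\ \|x\|^e\le n^2}\den(x)^{-J}\min\{1,n\|x\|^{-e}\}^J .
\]
Group the points according to $q=\den(x)$ and the least $j\in\N_0$ with
$\|x\|^e\le2^jn$. The last sum is then
\[
 \ll\sum_{q\ge1}q^{\gamma-J}\sum_{j\ge0}2^{-jJ}(2^jn)^{\kappa/e}g(n^2)
 \ll n^{\kappa/e}g(n^2).\qedhere
\]
\end{proof}

\subsection{Sign conditions and a quadratic twist}
By Jacobi's formula, the number of representations of $k\in\N$ as a sum of
eight squares is $r_8(k)=16\sum_{j\mid k}(-1)^{k+j}j^3$. As
$\sum_{i\ge2}i^{-3}<1$, it follows that $r_8(k)\asymp(1+k)^3$ for all
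$k\in\N_0$.

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
For $\mu\in\{1,2\}$ we adjoin new variables
$\varepsilon,\sigma,y_{ij},z_{ij},z_{ij}'$ and define $Y_\mu$ by the equations
\[
 \varepsilon^2=\varepsilon,\qquad \sigma^2=\mu\varepsilon,\qquad
 (1-\varepsilon)x_i=0\ \text{ for all }i,\qquad
 \varepsilon P_j(x)=0\ \text{ for all }j,
\]
\[
 x_i=y_{i1}^2+\dots+y_{i8}^2,\qquad z_{ij}'=(1+x_i)z_{ij}
 \qquad\text{for }i\in I,\ j\in\{1,2,3\}.
\]
We also adjoin $f$ unconstrained variables, with $f$ chosen so that $e$ divides
$\lambda=3|I|+f$. All equations have degree at most $e$. At a rational point of
$Y_1$, either $(x,\varepsilon)=(0,0)$ or $(x,\varepsilon)\in S\times\{1\}$. On
$Y_2$ only the first alternative occurs.

Fix such a pair $(x,\varepsilon)$ with $x\in q^{-1}\Z^l$ and $\|x\|\le T$. We
count its extensions with entries in $q^{-1}\Z$ and norm at most $T$. For each
$i\in I$ there are at most $r_8(q^2x_i)\ll q^6(1+x_i)^3$ choices for the
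$y_{ij}$ and $O\big((qT/(1+x_i))^3\big)$ choices for the $z_{ij}$. So there are
$O(q^{3\lambda}T^\lambda)$ extensions. For $q=1$ both estimates are also lower
bounds, and there are $\gg T^\lambda$ extensions. Hence
\begin{align*}
 N_{Y_1}(T,1)&\gg T^\lambda\big(1+N_S(T,1)\big),&
 N_{Y_1}(T,q)&\ll q^{\gamma+3\lambda}T^{\kappa+\lambda}g(T),\\
 N_{Y_2}(T,1)&\gg T^\lambda,&
 N_{Y_2}(T,q)&\ll q^{3\lambda}T^\lambda .
\end{align*}
Let $L_1,L_2$ be the associated weighted Lie lattices, formed with the same
sufficiently large $J$. By Propositions~\ref{prop:group}
and~\ref{prop:variety}, the groups $\Gamma=\Gamma_{L_1}$ and
$\Gamma'=\Gamma_{L_2}$ satisfy the stated estimates with one and the same
integer $D$, which absorbs $\lambda/e$. All steps are effective.

It remains to compare the Mal'cev completions. Let $\rho=(\rho_i)$ be the
diagonal change of variables that multiplies $\sigma$ by $\sqrt2$ and fixes all
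other variables. It turns each defining polynomial of $Y_2$ into $1$ or $2$
times the corresponding polynomial of $Y_1$. Consider the map
$a_\alpha\mapsto\rho^\alpha a_\alpha$ on $\R\otimes A$. It fixes $a_0$, matches
the linear forms $\ell_j$ up to these factors, and multiplies
\eqref{eq:matrix} by $\diag(1,\rho^\alpha)$ on the left and by
$\diag(1,\rho_i)$ on the right. It therefore extends, block by block, to a
diagonal isomorphism $\R\otimes L_1\to\R\otimes L_2$.
Proposition~\ref{prop:group} completes the proof.
\end{proof}

\section{Conjugacy growth of prescribed algebraic degree}\label{sec:alg}

\subsection{Heights on an elliptic curve}
To make use of Theorem~\ref{thm:transfer} we need systems whose behaviour
changes little when denominators are allowed. Let $E$ be the elliptic curve
$y^2=x^3-2$. It is classical that $E(\Q)$ is infinite cyclic; let $P$ be a
generator. For $k\in\Z$, write the $x$-coordinate of $kP$ as
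$(r_0:s_0)\in\mathbb P^1(\Q)$ with coprime integers $r_0,s_0$. By the theorem
of N\'eron and Tate \cite[Thm.~VIII.9.3]{Si}, there is a constant $h>0$ such
that
\begin{equation}\label{eq:height}
 \log(r_0^2+s_0^2)=hk^2+O(1).
\end{equation}
In the following, $|\cdot|$ denotes the Euclidean norm on $\R^m$, and a
\emph{$q$-point} is a point with all coordinates in $q^{-1}\Z$.

\begin{lemma}\label{lem:heights}
For each $m\in\N$ there are an explicit system, with solution set $X_m$, and a
map $X_m\to\Z^m$ with the following properties.
\begin{enumerate}
\item The fibre above $\bk\in\Z^m$ contains $O(q^{10m^2})$ $q$-points and at
least one integral point. Its integral points $x$ satisfy
$\log\|x\|\ll1+|\bk|^2$.
\item For every $Q\in\Z[k_1,\dots,k_m]$ of degree at most $2$ there are
monomials $M_Q^+,M_Q^-$ in the coordinates, positive on $X_m$, and a computable
constant $C_Q$ such that every $q$-point above $\bk$ satisfies
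\[
 \big|\log(M_Q^+/M_Q^-)-2hQ(\bk)\big|\le C_Q(1+\log q).
\]
For $Q=|\bk|^2$ one may take $M_Q^-=1$; we then write $M_0=M_Q^+$.
\end{enumerate}
\end{lemma}

\begin{proof}
First consider the system
\begin{equation}\label{eq:one}
 t^2=r^3-2s^6,\quad ur+vs^2=1,\quad H=r^2+s^4,\quad p=H-u^2-v^2,\quad p\ge0 .
\end{equation}
A rational solution has $(r,s)\ne(0,0)$ and determines a point
$(rs:t:s^3)=kP$ of $E$, with $x$-coordinate $(r:s^2)$. Write
$(r,s^2)=\pm\lambda(r_0,s_0)$ with $\lambda>0$. At a $q$-point, both
$q^2\lambda$ and $q/\lambda=\pm q(ur_0+vs_0)$ are integers. So
$q^{-2}\le\lambda\le q$, there are at most $q^3$ possible values of $\lambda$,
and \eqref{eq:height} gives
\begin{equation}\label{eq:H}
 \log H=hk^2+O(1+\log q).
\end{equation}
Given $k$ and $\lambda$, the numbers $r,s,t$ are determined up to sign. The
possible pairs $(u,v)$ then lie on a line, inside a disc of radius $\sqrt H$,
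at mutual distances at least $\sqrt H/(q\lambda)$. There are at most
$1+2q\lambda$ of them. Altogether $O(q^5)$ $q$-points lie above $k$.

For $k\ne0$ we can write $kP=(r/s^2,t/s^3)$ with integers $r,s,t$ such that $r$
and $s$ are non-zero and coprime. Choosing B\'ezout coefficients with
$|u|\le s^2$ and $|v|\le|r|$ gives an integral solution. For $k=0$ take
$(r,s,t,u,v)=(1,0,1,1,0)$. All coordinates of an integral solution are $O(H)$.

Now take one copy of \eqref{eq:one} for each of the affine forms
$\ell=k_i,\ k_i+1,\ k_i+k_j$ with $i<j$. There are at most $2m^2$ of these. Let
$P_\ell\in E(\Q)$ be the corresponding points, and impose
\[
 P_{k_i+1}=P_{k_i}+P,\qquad P_{k_i+k_j}=P_{k_i}+P_{k_j}.
\]
The graphs of translation by $P$ and of addition are closed subvarieties of
$(\mathbb P^2)^2$ and $(\mathbb P^2)^3$, defined over $\Q$. These conditions are
therefore given by fixed multihomogeneous integer polynomials. This defines
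$X_m$, and $\bk$ is determined by $P_{k_i}=k_iP$. Then $P_\ell=\ell(\bk)P$ for
all $\ell$, and (1) follows.

For (2), note that $2Q=\sum_\ell n_\ell\,\ell^2+\text{const}$ with integers
$n_\ell$. Define $M_Q^\pm$ by $M_Q^+/M_Q^-=\prod_\ell H_\ell^{\,n_\ell}$ and
apply \eqref{eq:H}. For $C_Q$ one can take an absolute constant times the sum
of the absolute values of the coefficients of $Q$.
\end{proof}

\subsection{Quadratic forms from a companion matrix}

\begin{lemma}\label{lem:forms}
For every real algebraic number $\beta$ there are $m,N\in\N$ and quadratic
forms $Q_1,\dots,Q_t\in\Z[k_1,\dots,k_m]$ such that
\[
 \max_{\xi\in\R^m,\ |\xi|=1}\ \min_jQ_j(\xi)=N\beta .
\]
\end{lemma}

\begin{proof}
Let $f$ be the minimal polynomial of $\beta$ over $\Q$, of degree $m$, and let
$K$ be its companion matrix. Choose rationals $b,b'$ with $\beta<b<b'$ such
that $f$ has no root in $(\beta,b']$. Let $\Pi$ consist of the rational
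quadratic forms
\[
 \langle K\xi,\xi\rangle-b|\xi|^2\qquad\text{and}\qquad
 \xi_i(K\xi)_j-\xi_j(K\xi)_i\quad(1\le i,j\le m).
\]
For a unit vector $\xi$ put $\lambda=\langle K\xi,\xi\rangle$ and
$\eta=\max_{\varpi\in\Pi}\varpi(\xi)\ge0$. Lagrange's identity gives
$|K\xi-\lambda\xi|\le m\eta$. Since $\lambda$ is bounded and $f(K)=0$, we get
\[
 |f(\lambda)|=|(f(\lambda)-f(K))\xi|\ll\eta .
\]
If $\beta\le\lambda\le b'$, then $\lambda-\beta\ll|f(\lambda)|$, because $\beta$
is a simple root. If $\lambda>b'$, then $\lambda-\beta\ll\lambda-b\le\eta$.
Hence there is $C\in\N$ such that $\lambda-C\eta\le\beta$ for all unit vectors.
Equality holds at a unit eigenvector of $K$ with eigenvalue $\beta$. Take the
forms $N(\langle K\xi,\xi\rangle-C\varpi(\xi))$ for $\varpi\in\Pi$, where $N$
clears the denominators.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Take $m,N,Q_j$ from Lemma~\ref{lem:forms}. Define $S$ by adjoining to the
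system for $X_m$ the variables $y,z,p_1,\dots,p_t$ and the conditions
\[
 z=M_0^{\,NB},\qquad p_j=M_{Q_j}^+-y^2M_{Q_j}^-,\qquad p_j\ge0,
\]
where $B\in\N$ is to be chosen. At a $q$-point above $\bk$ we have
\begin{equation}\label{eq:z}
 \log z=2hNB|\bk|^2+O(1+\log q),
\end{equation}
and the new sign conditions say precisely that
\begin{equation}\label{eq:y}
 |y|\le\min_j\big(M_{Q_j}^+/M_{Q_j}^-\big)^{1/2}
 =\exp\Big(h\min_jQ_j(\bk)+O(1+\log q)\Big).
\end{equation}
At an integral point, $y^2$ and $p_j$ are at most $M_{Q_j}^+$. So all
coordinates other than $z$ are bounded by $\exp(O(1+|\bk|^2))$, with a constant
independent of $B$. We can thus fix $B$ so large that every integral point
$x\in S$ above $\bk$ satisfies
\begin{equation}\label{eq:norm}
 \log\|x\|\le2hNB|\bk|^2+O(1).
\end{equation}

Consider a $q$-point of norm at most $T$. By \eqref{eq:z},
$2hNB|\bk|^2\le\log T+O(1+\log q)$. This leaves $O(q^m(1+\log T)^m)$ vectors
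$\bk$, each with $O(q^{10m^2})$ $q$-points of $X_m$ above it. Since
$\min_jQ_j(\bk)\le N\beta|\bk|^2$, the bound \eqref{eq:y} leaves
$O(q^{O(1)}T^{\beta/(2B)})$ values of $y$. The other variables are then
determined. Hence, for some $\gamma$,
\[
 N_S(T,q)\ll q^\gamma\,T^{\beta/(2B)}(1+\log T)^m .
\]

Conversely, let $\xi$ be a unit vector at which the maximum in
Lemma~\ref{lem:forms} is attained, and define $\tau>0$ by
$2hNB\tau^2=\log T$. Let $\bk$ be a lattice point nearest to $(\tau-m-1)\xi$.
For large $T$ we have $|\bk|\le\tau-1$, so by \eqref{eq:norm} all integral
points of $S$ above $\bk$ have norm at most $T$. Moreover,
$\min_jQ_j(\bk)\ge N\beta\tau^2-O(\tau)$. Fixing an integral point of $X_m$
above $\bk$ and letting $y$ run through the range \eqref{eq:y}, we find
\[
 N_S(T,1)\ge T^{\beta/(2B)}\exp\big(-O(\sqrt{\log T})\big).
\]

Let $e$ exceed the degrees of the equations of $S$. The Cartesian power
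$S^{2Be}$ is defined by equations of the same degrees, and its counting
function is $N_S(T,q)^{2Be}$. We apply Theorem~\ref{thm:transfer} to it, with
$\kappa=e\beta$, and obtain $c_{\Gamma'}(n)\simeq n^D$ and
\[
 n^{D+\beta}\exp\big(-O(\sqrt{\log n})\big)\preccurlyeq c_\Gamma(n)
 \preccurlyeq n^{D+\beta}(\log n)^{O(1)}.\qedhere
\]
\end{proof}

\section{The groups associated to a Diophantine equation}\label{sec:dioph}

Comparing heights lets us impose quadratic equations on $\bk$, but only up to
an error $O(1+\log q)$. We first rewrite an arbitrary equation in a form that
withstands such errors.

Let $F=\sum_\alpha f_\alpha k^\alpha\in\Z[k_1,\dots,k_l]$ have degree at most
$\delta$. Introduce unknowns $v_{i,j}$ for $1\le i\le l$, $2\le j\le2\delta$,
and $w_\alpha$ for $|\alpha|\le\delta$, and put $v_{i,1}=k_i$. Let
$\bk=(k,v,w)\in\Z^m$ be the vector of all unknowns. Let $\mathcal Q$ consist of
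the following polynomials of degree at most $2$:
\begin{align*}
 &v_{i,j+1}-k_iv_{i,j}\quad(j<2\delta),&
 &w_0-\sum\nolimits_iv_{i,2\delta},\\
 &w_{\alpha+\be_i}-k_iw_\alpha\quad(|\alpha|<\delta),&
 &\sum\nolimits_\alpha f_\alpha w_\alpha .
\end{align*}
Every zero $k$ of $F$ extends to a common zero $\bk$ of $\mathcal Q$ with
$|\bk|\ll\|k\|^{3\delta}$.

\begin{lemma}\label{lem:robust}
There is a constant $C_1$ with the following property. Let $\eta\ge1$, and let
$\bk\in\Z^m$ satisfy $|Q(\bk)|\le\eta$ for all $Q\in\mathcal Q$. If
$\|k\|\ge C_1\eta$, then $F(k)=0$ and $|\bk|\ge\frac14\|k\|^{3\delta}$.
\end{lemma}

\begin{proof}
By induction, $v_{i,j}=k_i^j+O(\eta\|k\|^{j-1})$. Hence
\[
 w_0=\sum\nolimits_ik_i^{2\delta}+O(\eta\|k\|^{2\delta-1})
 \ge\tfrac12\|k\|^{2\delta}
\]
if $C_1$ is large. Likewise $w_\alpha=w_0k^\alpha+O(\eta\|k\|^{\delta-1})$, so
that $w_0F(k)=O(\eta\|k\|^{\delta-1})$. For large $C_1$ this gives $|F(k)|<1$,
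that is, $F(k)=0$. For the last claim, consider $w_\alpha$ with
$\alpha=\delta\be_i$ and $|k_i|=\|k\|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dioph}]
Choose an integer $C_0\ge\max_{Q\in\mathcal Q}\exp(C_Q)$. Define $S$ by
adjoining to the system for $X_m$ the variables $p_Q^\pm$ and the conditions
\[
 p_Q^\pm=C_0M_Q^\pm-M_Q^\mp,\qquad p_Q^\pm\ge0\qquad(Q\in\mathcal Q).
\]
By Lemma~\ref{lem:heights}, each zero $k$ of $F$ gives an integral point
$x\in S$ with $\log\|x\|\ll\|k\|^{6\delta}$. Thus, for a suitable $C$ and all
large $T$,
\[
 1+N_S(T,1)\ge N_F\big(C^{-1}(\log T)^{1/(6\delta)}\big).
\]

Now consider a $q$-point of $S$ of norm at most $T$, lying above $\bk$. By
Lemma~\ref{lem:heights}(2) there is $\eta\asymp1+\log q$, with $\eta\ge1$, such
that $|Q(\bk)|\le\eta$ for all $Q\in\mathcal Q$. Applied to $M_0$, the same
lemma gives $|\bk|^2\ll\log T+\eta$. By Lemma~\ref{lem:robust}, either
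$\|k\|\ll\eta$, or else $F(k)=0$ and $\|k\|^{6\delta}\ll\log T$. Given $k$, each
further entry of $\bk$ is determined to within $\eta$ by the preceding ones.
Powers of $\eta$ are $O(q)$, so after enlarging $C$ we obtain
\[
 N_S(T,q)\ll q^{10m^2+1}N_F\big(C(\log T)^{1/(6\delta)}\big).
\]
The system and the exponent $10m^2+1$ are computable from $F$. Now apply
Theorem~\ref{thm:transfer} with $\kappa=0$, and enlarge $C$ once more.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:undec}]
For $F=k_1^2-2k_2^2-1$ we have $N_F(T)\asymp\log T$ for $T\ge2$, which gives the
first claim. Next take any integer polynomial $F$, regarded as a polynomial in
one additional variable. If $F$ has no integral zero, then
$c_\Gamma\simeq n^D\simeq c_{\Gamma'}$. If it has one, then $N_F(T)\gg T$. In
this case $c_\Gamma(n)/n^D\to\infty$ while $\deg c_\Gamma=D$, so $c_\Gamma$ is
equivalent to no power of $n$. An algorithm for either of the two problems
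would thus decide whether $F$ has an integral zero. This is impossible, by the
theorem of Davis, Putnam, Robinson and Matiyasevich~\cite{Ma}.
\end{proof}

\section{Rings of integers and profinite completions}\label{sec:prof}

Rings of integers give a more direct source of groups with isomorphic
completions. We begin with an elementary example, which may well be known to
experts. It shows that quasi-isometry invariance fails already in class two,
though here only by a logarithmic factor.

\begin{example}
Let $\fo=\Z[\sqrt2]$. Both $\Heis(\Z)^2$ and $\Heis(\fo)$ are lattices in
$\Heis(\R)^2$, and the first has conjugacy growth $n^4(\log n)^2$. In the
second, the number of classes above a non-zero pair $(x,y)\in\fo^2$ is the norm
$\mathrm N\mathfrak a$ of the ideal $\mathfrak a=x\fo+y\fo$. Non-zero elements
of $\mathfrak a$ have length $\gg(\mathrm N\mathfrak a)^{1/2}$. For pairs of
length $O(n)$ we therefore have $\mathrm N\mathfrak a\ll n^2$, and each
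$\mathfrak a$ arises from $O(n^4/(\mathrm N\mathfrak a)^2)$ pairs. Including the
centre, we get
\[
 c_{\Heis(\fo)}(n)\ll n^4+n^4\sum_{\mathrm N\mathfrak a\ll n^2}
 \frac1{\mathrm N\mathfrak a}\ll n^4\log n .
\]
\end{example}

\begin{proof}[Proof of Theorem~\ref{thm:prof}]
We use a classical failure of the Hasse principle. Let $\fo_1$ and $\fo_2$ be
the maximal orders of
\[
 \Q\times\Q\times\Q(\sqrt{13},\sqrt{17})\qquad\text{and}\qquad
 \Q(\sqrt{13})\times\Q(\sqrt{17})\times\Q(\sqrt{221}).
\]
In every completion $\Q_v$, one of $13,17,221$ is a square, and the other two
define the same quadratic \'etale algebra $F_v$. Both algebras above then
become $\Q_v^2\times F_v^2$. Hence $\fo_1$ and $\fo_2$ are isomorphic over $\R$
and over every $\Z_p$, and such isomorphisms preserve traces.

For $\mu\in\{1,2\}$ fix a basis of $\fo_\mu$ and let $A=\Z\oplus\fo_\mu$, with
weights $1$ and $2$. Thus $d=13$, and we write $a=(a_0,\sigma)$. We use a fifth
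type of block: $U=Z=\fo_\mu$, with $Z$ of weight $4$, $[U,U]=0$ and
$[a,u]=\sigma u$. Its function is
\[
 \vartheta(a)\asymp n^6/\,|\sigma\fo_\mu\cap Z[n]| .
\]
Put $J=N+d$. Let $L_\mu$ be the amalgam of $J$ such blocks, $d$ blocks of type
I, $6J+d$ blocks of type II for the form $\ell(a)=\tr(\sigma)-a_0$, and $6J+3d$
blocks of type IV. By Proposition~\ref{prop:group}, the groups
$\Gamma_\mu=\Gamma_{L_\mu}$ have isomorphic real Mal'cev completions and
isomorphic pro-$p$ completions for all $p$. Hence their profinite completions
are isomorphic.

Put $W=12J+4d$. For $\mu=1$, let $\iota=(1,0,0)\in\fo_1$ and $a=(n,n\iota)$,
which lies in $A(n)$ for large $n$. Then $\ell(a)=0$, and
$\sigma\fo_1=\Z n\iota$ has $O(n^3)$ points in $Z[n]$. With
Lemma~\ref{lem:theta} this gives $\Theta(a)\gg n^{W+3J}$.

For $\mu=2$, let $a\in A(n)$. Suppose first that $a_0\ne0$ and $\ell(a)=0$.
Then $\sigma\ne0$. As $\fo_2$ has no direct factor $\Z$, the ideal
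$\sigma\fo_2$ contains two independent vectors of length $O(n^2)$, and so it
has $\gg n^4$ points in $Z[n]$. Thus $(n/|a_0|)\Theta(a)\ll n^{W+2J}$. In the
remaining cases we use the trivial bound $\vartheta\ll n^6$ for the new blocks.
If $a_0\ne0$ and $\ell(a)\ne0$, we get $(n/|a_0|)\Theta(a)\ll n^{12J+3d}$. If
$a_0=0$, we get $n^d\,\Theta(a)\ll n^{12J+3d}$.

Lemma~\ref{lem:product} now gives $b_{L_1}(n)\gg n^{\wt Z+W+2J+N}$ and
$b_{L_2}(n)\ll n^{\wt Z+W+2J}$. The theorem follows from
Proposition~\ref{prop:group}.
\end{proof}

\end{document}
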